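\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{question}[definition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{result}[definition]{Result}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\rprt}{\operatorname{\mathsf{Re}}}
\newcommand{\iprt}{\operatorname{\mathsf{Im}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\clos}[1]{\overline{#1}}
\newcommand{\wt}{\widetilde}
\newcommand{\bdy}{\partial}
\new€OMPLACEHOLDER
\newcommand{\C}{\mathbb{C}}
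\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\Am}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[2]{\smallskip\noindent{\bf Step~#1.} {\itshape #2}\ }

\begin{document}
\title[Parabolic flows and the Greene-Krantz conjecture]{Denjoy-Wolff points of parabolic flows and the Greene-Krantz conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Denjoy-Wolff property, visibility, horosphere, automorphism group, finite type, polynomial ellipsoid.}
\subjclass[2020]{Primary: 32M05, 32H50; Secondary: 32F45, 32T25, 32H40.}

\begin{abstract}
In this article, we prove the Greene-Krantz conjecture for all smoothly bounded pseudoconvex domains in $\C^d$. More precisely, we show that such a domain has noncompact automorphism group if and only if it is biholomorphic to a polynomial ellipsoid, by a map that is a diffeomorphism of the closures. Nothing is assumed about the type of the boundary, about analytic discs in it, or about the boundary regularity of automorphisms.

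The main step is a Denjoy-Wolff theorem for parabolic flows that requires no visibility. As an application, every automorphism with divergent iterates has a Denjoy-Wolff point, and the existence of one such automorphism forces the domain to be a visibility domain with the Denjoy-Wolff property.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

In this article, we determine the smoothly bounded pseudoconvex domains on which a sequence of automorphisms can converge to the boundary. We approach this problem through iteration theory, and we begin by recalling the background.

A bounded domain has the {\em Denjoy-Wolff property} if, for each holomorphic self-map, either all orbits are relatively compact or the iterates converge locally uniformly to one boundary point. Benini and Bracci \cite{BB} showed that, for simply connected planar domains, this property is decided by the parabolic automorphisms alone, and that it holds exactly when each horosphere touches the boundary at one point. Rawat and Sarkar \cite{RS} extended the horosphere criterion to many multiply connected domains. In several variables the main sufficient condition is {\em visibility}: Kobayashi almost-geodesics joining neighborhoods of two distinct boundary points must meet a fixed compact set \cite{BZ,BM}. Smoothness alone is not sufficient, even for convex domains, as Bracci and \"Okten showed \cite{BO}. This suggests the following question.

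\begin{question}\label{Q}
Does every automorphism of a smoothly bounded pseudoconvex domain whose iterates diverge have a Denjoy-Wolff point? Which domains admit such an automorphism?
\end{question}

\subsection{The classification theorem}
Greene and Krantz \cite{GK} conjectured that if an orbit of $\Aut(\Omega)$ accumulates at a boundary point of a smoothly bounded pseudoconvex domain $\Omega$, then that point is of finite type. The expected list of domains comes from the work of Bedford and Pinchuk; see the survey \cite{IK}.

\begin{definition}
A {\em polynomial ellipsoid} is a domain
\[
E_P=\{(z,w)\in\C^{d-1}\times\C:|w|^2+P(z)<1\},\qquad P(z)=\sum c_{IJ}z^I\bar z^J,
\]
where $P$ is plurisubharmonic and positive off the origin and, for some positive integers $m_j$, the sum is over the multi-indices with $\sum I_j/m_j=\sum J_j/m_j=1$.
\end{definition}

Wong \cite{Wong} and Rosay \cite{Rosay} treated strongly pseudoconvex accumulation points. Bedford and Pinchuk treated real-analytic domains in $\C^2$ and finite type domains of Levi corank one \cite{BP88,BP91}. For convex domains one has the following.

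\begin{result}[\cite{BP94,Zimmer}]
Let $\Omega$ be a smoothly bounded convex domain with noncompact automorphism group. Suppose that $\Omega$ is of finite type, or that orbits of $\Aut(\Omega)$ accumulate at two boundary points with different complex tangent hyperplanes. Then $\Omega$ is biholomorphic to a polynomial ellipsoid.
\end{result}

Other work on the Greene-Krantz conjecture concerns exponentially flat points \cite{KK}, convex domains in $\C^2$ \cite{Krantz}, and contracting or hyperbolic accumulation points \cite{KY,SYKim}. We now state our main result.

\begin{theorem}\label{Thm:Main}
Let $\Omega\subset\C^d$, $d\geq2$, be a bounded pseudoconvex domain with $C^\infty$ boundary. The following are equivalent:
\begin{enumerate}
\item $\Aut(\Omega)$ is not compact;
\item there is a biholomorphism of a polynomial ellipsoid onto $\Omega$ that extends to a $C^\infty$ diffeomorphism of the closures.
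\end{enumerate}
\end{theorem}

\begin{corollary}[The Greene-Krantz conjecture]\label{Cor:GK}
If $\Omega$ is as above and $\Aut(\Omega)$ is not compact, then every point of $\bdy\Omega$ is of finite D'Angelo type.
\end{corollary}

Together with Theorem~\ref{Thm:Main}, the next corollary answers Question~\ref{Q}.

\begin{corollary}\label{Cor:DW}
If $\Omega$ is as above and $\Aut(\Omega)$ is not compact, then $\Omega$ is a visibility domain with the Denjoy-Wolff property. In particular, on every smoothly bounded pseudoconvex domain, an automorphism either has relatively compact orbits or its iterates converge to a single boundary point.
\end{corollary}

\begin{remark}
The conjecture is sometimes stated without pseudoconvexity. We do not address that version.
\end{remark}

\subsection{The plan of the proof}
A divergent sequence of automorphisms produces a holomorphic vector field $X$ whose flow exists for all times in the upper half-plane (Section~\ref{Sec:Limit}). This idea is due to Bedford and Pinchuk; compare also Frankel \cite{Frankel}. If $\bdy\Omega$ contains analytic discs, as it does for the worm domain, then $X$ may at first be multivalued. In Section~\ref{Sec:Reg}, we show that such fields are smooth up to the boundary. In Section~\ref{Sec:DW}, which is the heart of the article, we show that $X$ is single-valued, that it has exactly one zero, and that its flow converges to this zero. In Section~\ref{Sec:Slide}, we slide automorphisms along the boundary to obtain new ones. This yields a contraction in Section~\ref{Sec:Proofs}, and then the classification.

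\subsection{Notations}
Throughout, $\Omega$ is as in Theorem~\ref{Thm:Main}.
\begin{itemize}
\item $\HH$ is the open upper half-plane, $\delta$ is the distance to $\bdy\Omega$, and $K_\Omega$ is the Kobayashi distance. We fix a closed ball $K_0\subset\Omega$ with center $z_0$.
\item $r$ is a smooth defining function of $\Omega$, constant outside a large ball. We put $\omega_z=-2i\,\partial r_z$, so that $dr=-\iprt\omega$. The complex Hessian is denoted by $\Lv$.
\item $G=\Aut(\Omega)$, $G_0$ is its identity component, and $\g$ is its Lie algebra, which consists of the holomorphic vector fields that are complete in real time.
\item Vector fields are $\C^d$-valued maps and act on functions as $(1,0)$-derivations. We write $g^*V=(Dg)^{-1}(V\circ g)$.
\item Constants may change from line to line. We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$.
\end{itemize}

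\section{Auxiliary results}

\subsection{Some classical results}
\begin{result}[H.~Cartan; see \cite{Nar}]\label{Res:Cartan}
The group $G$ is a Lie group that acts properly. A limit of automorphisms is an automorphism or maps $\Omega$ into $\bdy\Omega$. A holomorphic self-map whose Jacobian has modulus one at a fixed point is an automorphism. A holomorphic map tangent to the identity at a fixed point, with iterates uniformly bounded near that point, is the identity.
\end{result}

In particular, if $V\in\g$ vanishes at $z\in\Omega$, then $DV(z)$ is diagonalizable with imaginary eigenvalues, and $DV(z)=0$ implies $V=0$.

\begin{result}[\cite{DF77}]\label{Res:DF}
There are $\eta\in(0,1)$ and a continuous plurisubharmonic function $\varrho$ on $\Omega$ with $-\varrho\asymp\delta^\eta$.
\end{result}

Hence $\Omega$ is {\em taut}: a limit of holomorphic maps into $\Omega$ maps into $\Omega$ or into $\bdy\Omega$.

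\begin{result}[Kohn; see \cite{CS}]\label{Res:Kohn}
Every $\bar\partial$-closed $(0,1)$-form that is smooth on $\clos\Omega$ equals $\bar\partial v$ for some $v\in C^\infty(\clos\Omega)$.
\end{result}

We often use Glaeser's inequality \cite{Glaeser}: a nonnegative function $u$ on $\R$ with $|u''|\leq C$ satisfies $|u'|^2\leq2Cu$. We also use that, for holomorphic $f$ with $|f|\leq1$ on $\Omega$,
\begin{equation}\label{Eq:Cauchy}
|Df(z)|\lesssim\delta(z)^{-1},\qquad |Df(z)\xi|\lesssim\delta(z)^{-1/2}|\xi|\ \text{ if }|\omega_z(\xi)|\lesssim\delta(z)^{1/2}|\xi|.
\end{equation}
Finally, the Poisson formula on half-discs shows that a positive superharmonic function $u$ on $\HH$ satisfies
\begin{equation}\label{Eq:Poisson}
u(t)\geq\frac2\pi\,\iprt t\ \limsup_{s\to\infty}\frac1s\int_0^\pi u(se^{i\theta})\sin\theta\,d\theta .
\end{equation}

\begin{lemma}\label{Lem:Depth}
Let $0<b\leq1\leq L$ and let $f:\{\iprt t>-b,\ |t|<2L\}\to\Omega$ be holomorphic. For $\iprt t\geq0$ and $|t|\leq L$ we have
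$\delta(f(t))\geq C^{-1}\big(b\,\delta(f(0))/(1+|t|)\big)^C$, where $C$ depends only on $\Omega$.
\end{lemma}
\begin{proof}
On the disc $|t|\leq cb\,\delta(f(0))$ we have $\delta\circ f\geq\delta(f(0))/2$. Compare the positive superharmonic function $-\varrho\circ f$ with the harmonic measure of this disc.
\end{proof}

\subsection{The rotation of the normal}
Pseudoconvexity gives the standard inequality
\begin{equation}\label{Eq:Levi}
\Lv r(z;\xi)\geq-C\big(|\xi||\omega_z(\xi)|+|r(z)||\xi|^2\big).
\end{equation}

\begin{lemma}\label{Lem:Theta}
Let $p\in\bdy\Omega$ and $\omega_p(\nu)=1$. Near $p$, the function $\theta(z)=\arg\omega_z(\nu)$ satisfies
\[
|\Lv\theta(z;\xi)|^2\lesssim|\xi|^2\big(|\Lv r(z;\xi)|+|\xi||\omega_z(\xi)|+|r(z)||\xi|^2\big).
\]
\end{lemma}
\begin{proof}
By smoothness, it suffices to consider $z\in\bdy\Omega$ and $\omega_z(\xi)=0$. Choose linear coordinates with $\nu=\partial_w$. For a constant vector $e$ with no $w$-component, put $\xi=e-(r_e/r_w)\partial_w$ and $\lambda=\Lv r(\cdot\,;\xi)$. Since $\partial_w\xi^w=-\xi(r_w)/r_w$ and $\partial_w\bar\xi^w=-\bar\xi(r_w)/r_{\bar w}$, we get
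\[
\lambda_w/r_w=\Lv(\log r_w)(\cdot\,;\xi)-|\bar\xi(r_w)/r_w|^2 .
\]
Thus $-2\Lv\theta(\cdot\,;\xi)=2\rprt(i\lambda_w/r_w)$. This is the derivative of $\lambda$ along a real field tangent to $\bdy\Omega$. Since $\lambda\geq0$ on $\bdy\Omega$, Glaeser's inequality applies.
\end{proof}

\begin{lemma}\label{Lem:Conormal}
Let $h:\Omega\to\bdy\Omega$ be holomorphic. Locally there is a real function $\psi$, unique up to an additive constant, such that $e^\psi\omega_h$ is holomorphic. Moreover $|d\psi(\xi)|\lesssim|Dh\,\xi|$.
\end{lemma}
\begin{proof}
Since $r\circ h=0$ and the Levi form is semidefinite, the range of $Dh$ lies in its kernel. So $\bar\partial(\omega_h)$ vanishes on $\ker\omega_h$, and $\omega_h/\omega_h(\nu)$ is holomorphic. By Lemma~\ref{Lem:Theta}, locally $\theta\circ h=\iprt F$ with $F$ holomorphic. Then $e^F\omega_h/\omega_h(\nu)$ is a positive multiple of $\omega_h$. The remaining assertions follow from $(\bar\partial\psi)\,\omega_h=-\bar\partial(\omega_h)$.
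\end{proof}

\subsection{Twisted fields}
Let $\wt\Omega$ be the interior of the covering of $\clos\Omega$ with deck group $\Z^k=H_1(\Omega;\Z)/\text{torsion}$. The function $\psi$ above is single-valued on $\wt\Omega$. We use the coordinates of $\C^d$ on this covering. In particular, maps into $\wt\Omega$ are bounded in these coordinates, and Cauchy estimates apply to them.

\begin{definition}
A {\em twisted field} is a holomorphic vector field $X$ on $\wt\Omega$ such that $X\circ\gamma=\chi(\gamma)X$, with a constant $\chi(\gamma)>0$, for each deck transformation $\gamma$. It is {\em tempered} if $|X|\lesssim\delta^{-C}$ near each boundary point of the covering.
\end{definition}

\section{Boundary regularity of complete vector fields}\label{Sec:Reg}

The next proof uses Bell's pairing of tempered holomorphic functions with smooth functions \cite{Bell}. It also uses a quantitative form of the familiar fact that strictly plurisubharmonic functions attain their maxima at strongly pseudoconvex points.

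\begin{proposition}\label{Prop:Smooth}
Let $X$ be a tempered twisted field that is complete in real time. Then $X$ is smooth up to the boundary, and $\omega(X)$ is real there.
\end{proposition}
\begin{proof}
\step{1}{The boundary distribution of $\omega(X)$ is real.}
By Result~\ref{Res:Kohn}, there is a holomorphic map $\ell:\wt\Omega\to\C^k$, smooth up to the boundary, with $\ell\circ\gamma=\ell+\gamma$ for $\gamma\in\Z^k$. Its imaginary part is bounded. Let $f_1,f_2$ be holomorphic polynomials multiplied by $e=\exp(-\sum\ell_j^2)$. If $\varphi_t$ is the flow, the operators $U_tf=(f\circ\varphi_t)\det D\varphi_t$ are unitary on the Bergman space of $\wt\Omega$, and
\[
|U_tf_j-f_j-t\dv(f_jX)|\lesssim t^2\delta^{-C}e^{C|\ell|},\qquad |t|\leq1 .
\]
Indeed, this is a Cauchy estimate when $|t|$ is smaller than a suitable power of $c\,\delta e^{-|\ell|}$, and otherwise it follows from $|U_tf_j|\lesssim\delta^{-d}$.

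For holomorphic $F$ with $|F|\leq\delta^{-C}e^{C|\ell|}$, integration by parts shows that $\lim_{\eps\to0}\int_{r<-\eps}F\bar f_j$ exists and is bounded independently of $F$. So we may differentiate $\langle U_tf_1,f_2\rangle=\langle f_1,U_{-t}f_2\rangle$ at $t=0$. By Stokes' theorem,
\[
\lim_{\eps\to0}\int_{r=-\eps}f_1\bar f_2\,\iprt\omega(X)\,\frac{dS}{|\nabla r|}=0 .
\]
Sum over the sheets. We find that the boundary distribution of $\iprt\omega(X)$, multiplied by the positive smooth function $\sum_\gamma\chi(\gamma)|e\circ\gamma|^2/|\nabla r|$, annihilates all polynomials in $z,\bar z$. Hence it vanishes.

\step{2}{Reflection.}
Write $\Omega$ locally as $\{\iprt w>a(z',\rprt w)\}$. Extend $a$ almost analytically in its last variable and put $w=\zeta+ia(z',\zeta)$. Then $\Omega$ becomes $\{\iprt\zeta>0\}$. Call a function $F$ there {\em admissible} if all its derivatives are tempered and $\partial F/\partial\bar\zeta$ extends smoothly by zero. The components of $X$ are admissible, and every smooth function on $\bdy\Omega$ has a smooth admissible extension.

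If $F$ is admissible and $\iprt F$ has smooth boundary values, then $F$ is smooth up to the boundary. Indeed, after subtracting a Cauchy transform and a Schwarz integral, both smooth, $F$ is holomorphic in $\zeta$ with real boundary values. Then $F$ and its $z'$-derivatives extend by reflection.

By Step~1, it follows that $\omega(X)$ has smooth boundary values. Applying tangential $(0,1)$-fields, we see that the same holds for $\Lv r(X,L)$ whenever $L$ is a smooth tangential $(1,0)$-field. Let $\Pi$ be the orthogonal projection onto $\ker\omega$, and define a smooth Hermitian matrix $\Am\geq0$ on $\bdy\Omega$ by
\[
\langle\Am u,u\rangle=|\omega(u)|^2+\Lv r(\Pi u).
\]
Then $\Am X$ has smooth boundary values. So $\wt\Am X$ is smooth up to the boundary, where $\wt\Am$ is a smooth admissible extension of $\Am$.

\step{3}{A gain of one quarter of a derivative.}
Suppose that $|\nabla^jX|\lesssim1+\delta^{s-j}$ for all $j$, where $s$ is irrational. This holds for some $s$. It suffices to deduce the same estimate with $s+\frac14$. Fix an integer $n>s+3$ and put $S=\delta^{s-n}$.

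Let $z$ be near the boundary, and let $y$ be a boundary point on the same $w$-line with $|z-y|\lesssim\delta(z)$. Write $X^{(j)}=\partial_w^jX(z)$, and let $\Am'$ be the derivative of $\Am$ along the boundary of this line. Since $\partial_w^j(\wt\Am X)$ is bounded, the Leibniz rule gives
\begin{gather*}
|\Am(y)X^{(n)}|\lesssim\delta S,\qquad|\Am(y)X^{(n-1)}|\lesssim\delta^2S,\\
\Am(y)X^{(n)}=\delta\,\Am'(y)u+O(\delta^2S),
\end{gather*}
where $u$ is a combination of $X^{(n)}$ and $X^{(n-1)}/\delta$ with bounded scalar coefficients. Every such combination $x$ satisfies $|\langle\Am'x,x\rangle|\lesssim|x|\langle\Am x,x\rangle^{1/2}\lesssim\delta^{1/2}S^2$, by Glaeser's inequality. By polarization,
\begin{equation}\label{Eq:Gain}
\langle\Am(y)X^{(n)},X^{(n)}\rangle\lesssim\delta^{3/2}S^2 .
\end{equation}

We may assume $\nabla^nX\not\equiv0$. Choose a smooth function $\chi_0$ such that $e^{\chi_0}|\nabla^nX|$ descends to $\Omega$. For $\eps>0$, the function
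\[
\Theta=\log|\nabla^nX|+\chi_0+\tau|z|^2+\big(n-s-\tfrac14\big)\log|r|+\log\frac{|r|}{|r|+\eps}
\]
tends to $-\infty$ at $\bdy\Omega$. At a maximum point $z$ we have $\Lv\Theta\leq0$, and so
\[
\Lv r(z;\xi)\geq c(\tau-C)\delta(z)|\xi|^2\qquad\text{for }\xi\in\ker\omega_z .
\]
Fix $\tau$ large. If $z$ is near the boundary, then $\Am(y)\geq\delta(z)$, and \eqref{Eq:Gain} gives $|X^{(n)}|\lesssim\delta^{1/4}S$. The $n$-th derivatives in finitely many transversal directions span all derivatives of order $n$. Hence $\max\Theta$ is bounded independently of $\eps$. Letting $\eps\to0$, we get $|\nabla^nX|\lesssim\delta^{s+1/4-n}$. The other derivatives are estimated by integration and by Cauchy estimates.
\end{proof}

\begin{corollary}\label{Cor:Smooth}
Every $V\in\g$ is smooth on $\clos\Omega$ and tangent to $\bdy\Omega$. Hence $G_0$ acts on $\clos\Omega$ by diffeomorphisms.
\end{corollary}
\begin{proof}
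We need only show that $V$ is tempered. Let $\varphi_t$ be its flow. A Littlewood-Paley decomposition in $t$ gives
\[
V=F_{-1}+\sum_{j\geq0}2^jF_j,\qquad F_j(z)=\int_\R\varphi_{2^{-j}t}(z)\vartheta(t)\,dt .
\]
Here $F_{-1}$ is bounded, and $\vartheta$ is a Schwartz function whose Fourier transform is supported in $1\leq|\tau|\leq4$. The $F_j$ are holomorphic and uniformly bounded. For $z\in K_0$, the map $t\mapsto\varphi_t(z)$ is bounded and holomorphic in a fixed strip about $\R$. So $|F_j|\lesssim\exp(-c2^j)$ on $K_0$. The two-constants theorem and Hopf's lemma give $|F_j|\lesssim\exp(-c2^j\delta)$ on $\Omega$. Thus $|V|\lesssim1/\delta$.
\end{proof}

\section{Limit fields and their horospheres}\label{Sec:Limit}

\begin{definition}
A twisted field $X$ is {\em inward} if its flow $\varphi_t$ is defined on $\wt\Omega$ for all $t\in\clos\HH$. An inward field is {\em parabolic} if
\begin{itemize}
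\item[(i)] it is smooth up to the boundary and has no zero in $\wt\Omega$, and
\item[(ii)] it has a zero on the boundary, and $DX$ is nilpotent at every such zero.
\end{itemize}
\end{definition}

A smooth inward field satisfies $\omega(X)\geq0$ on the boundary. We define its {\em height} by
\[
H(z)=\sup\{s\geq0:z\in\varphi_{is}(\wt\Omega)\}.
\]
The sets $\{H>s\}$ play the role of horospheres.

\begin{lemma}\label{Lem:Height}
Let $X$ be an inward field without zeros in $\wt\Omega$. Then $\varphi_t(z)$ is defined for $\iprt t>-H(z)$, we have $H\circ\varphi_t=H+\iprt t$ and $0<H\lesssim1/|X|$, and $-H$ is plurisubharmonic.
\end{lemma}
\begin{proof}
The maps $\varphi_t$ are injective and open, and they are automorphisms for real $t$. This and a Cauchy estimate give the first assertions and the lower semicontinuity of $H$. Let $f:\clos\D\to\wt\Omega$ be holomorphic, and let $q$ be a polynomial with $H\circ f>\iprt q$ on $\bdy\D$. The map $(\zeta,t)\mapsto\varphi_{t-q(\zeta)}(f(\zeta))$ is defined for $|\zeta|$ near $1$ and $t\in\HH$, and for all $\zeta$ when $\iprt t$ is large. By Hartogs' theorem and pseudoconvexity, its projection extends to a map $\D\times\HH\to\Omega$. The lift of this extension consists of orbits of $X$. Hence $H\circ f\geq\iprt q$ on $\D$.
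\end{proof}

\begin{theorem}\label{Thm:Limit}
Suppose that $g_n\in G$ converge to $h:\Omega\to\bdy\Omega$. Put $\delta_n=\min_{K_0}|r\circ g_n|$, and let $\sigma=e^\psi\omega_h$ be as in Lemma~\ref{Lem:Conormal}. Then, along a subsequence,
\[
\delta_n(Dg_n)^{-1}\xi\longrightarrow\sigma(\xi)X\qquad(\xi\in\C^d)
\]
locally uniformly, where $X$ is a parabolic field. Moreover, $|r\circ g_n|\asymp\delta_n$ on each compact subset of $\Omega$.
\end{theorem}

We call such an $X$ a {\em limit field} of $(g_n)$.

\begin{proof}
\step{1}{The field and its flow.}
Hopf's lemma for $\varrho\circ g_n$ gives
\begin{equation}\label{Eq:Lower}
\delta(g_n(z))\gtrsim\delta_n\,\delta(z)^{1/\eta}.
\end{equation}
Apply \eqref{Eq:Cauchy} to $g_n^{-1}$. A subsequence of $M_n=\delta_n(Dg_n)^{-1}$ then converges to a holomorphic matrix $M$, with $|M|\lesssim\delta^{-1/\eta}$, that vanishes on $\ker\omega_h$. So $M\xi=\sigma(\xi)X$ for a twisted field $X$. Since $|\nabla\psi|\lesssim1/\delta$, the functions $e^{\pm\psi}$ and the field $X$ are tempered.

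For $z\in\wt\Omega$, let $\nu_n$ be the shortest vector with $\omega_{g_n(z)}(\nu_n)=e^{-\psi(z)}$, and put
\[
c_n(t)=g_n^{-1}\big(g_n(z)+t\delta_n\nu_n\big).
\]
We have
\begin{equation}\label{Eq:Level}
r\big(g_n(z)+t\delta_n\nu_n\big)=r(g_n(z))-\delta_ne^{-\psi(z)}\iprt t+O(|t\delta_n\nu_n|^2).
\end{equation}
By \eqref{Eq:Lower} and tautness, the $c_n$ subconverge to a curve $c$ in $\Omega$ defined near $\clos\HH$. The map $h$ is constant on $c$, and so $\sigma$ is constant on its lift. Since $c_n'=M_n\nu_n$, this lift is the orbit of $X$ through $z$. Thus $X$ is inward and $X\sigma=0$. By Proposition~\ref{Prop:Smooth}, $X$ is smooth up to the boundary.

Suppose that $X\equiv0$. Repeat the construction at points $z_n\in K_0$ with $|r(g_n(z_n))|=\delta_n$, with $\nu_n$ normalized by $\omega(\nu_n)=1$. The curves subconverge to a constant on $\{\iprt t>-1\}$, while $|r\circ g_n\circ c_n|/\delta_n\to1+\iprt t$. This contradicts \eqref{Eq:Lower}. So $X\not\equiv0$.

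\step{2}{The Jacobian.}
We claim that, for $z$ in a fixed compact subset of the closed covering and $t\in\clos\HH$,
\begin{equation}\label{Eq:Jac}
|\det D\varphi_t(z)|\geq C^{-1}\big(\delta(z)/(1+|t|)\big)^C .
\end{equation}
Write $a\preceq b$ if $a\leq C((1+|t|)/\delta(z))^Cb$ for all $n\geq n(z)$, with $C$ independent of $z$ and $t$. Let $J_n=\det Dg_n$ and $j_n(t)=J_n(z)/J_n(c_n(t))$. Then $j_n'/j_n=\dv(M_n\nu_n)\circ c_n$. As $X\sigma=0$, it follows that $j_n(t)\to\det D\varphi_t(z)$.

Consider the half-disc $\iprt t\geq0$, $|t|\leq\delta_n^{-\kappa}$, where $\kappa>0$ is small. By \eqref{Eq:Lower}, \eqref{Eq:Level} and Lemma~\ref{Lem:Depth}, the point $z'=c_n(t)$ satisfies $1\preceq\delta(z')$ there. On the circular arc, \eqref{Eq:Cauchy} therefore gives $|1/j_n|\preceq\delta_n^{-d}=|t|^{d/\kappa}\preceq1$. For real $t$ we have $dr_{g_n(z)}(t\nu_n)=0$, so
\[
\big|r(g_n(\zeta)-t\delta_n\nu_n)-r(g_n(\zeta))\big|\lesssim|t\delta_n\nu_n|\big(|g_n(\zeta)-g_n(z')|+|t\delta_n\nu_n|\big).
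\]
If $\kappa$ is small enough, \eqref{Eq:Lower} shows that $\zeta\mapsto g_n^{-1}(g_n(\zeta)-t\delta_n\nu_n)$ is defined on a ball about $z'$ of radius $\succeq1$. This map is bounded, and its Jacobian at $z'$ is $1/j_n(t)$. So $|1/j_n|\preceq1$ on the real segment as well. The maximum principle for $1/(j_n(t)(t+i)^C)$ gives \eqref{Eq:Jac}.

\step{3}{The linear part at a zero.}
Let $X(y)=0$ and $B=DX(y)$. If $y\in\wt\Omega$, then $e^{tB}$ is bounded on $\clos\HH$. So $B$ is diagonalizable with spectrum in $i[0,\infty)$, and \eqref{Eq:Jac} forces $B=0$. Then $X\equiv0$ by Result~\ref{Res:Cartan}, which is false. So $X$ has no interior zero. This also proves the last assertion of the theorem: if $z_n\to z\in\Omega$ and $|r(g_n(z_n))|/\delta_n\to\infty$ along a subsequence, then $M(z)=0$ by \eqref{Eq:Cauchy}.

Now let $y$ be a boundary point. For each $t\in\clos\HH$, the map $e^{tB}$ preserves $\{\iprt\omega_y\geq0\}$. Hence $\omega_y\circ B=0$. Let $\omega_y(\nu)=1$ and $x=y+i\eps\nu$.

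Suppose that for some unit $t\in\clos\HH$, the largest real part $\beta$ of an eigenvalue of $tB$ is positive. A corresponding unit eigenvector $e$ lies in $\ker\omega_y$. Choose $s$ with $e^{\beta s}=\eps^{-2/3}$. Gronwall's inequality gives
\[
D\varphi_{st}(x)=e^{stB}+O(\eps^{-1/3-o(1)}).
\]
So $|D\varphi_{st}(x)e|\asymp\eps^{-2/3}$, contrary to \eqref{Eq:Cauchy}. Thus the spectrum of $B$ lies in $i[0,\infty)$.

It follows that, for each $K$ and all small $\eps$, the orbit $\varphi_{is}(x)$ stays within $\sqrt\eps$ of $y$ for $0\leq s\leq K\log(1/\eps)$. If $\operatorname{tr}B=i\beta'\neq0$, the Jacobian at the final time has modulus $\eps^{K\beta'+o(1)}$. For large $K$ this contradicts \eqref{Eq:Jac}. So $B$ is nilpotent.

\step{4}{There is a zero.}
Suppose not. Then $|DX|\lesssim|X|$ on the closed covering. Hence $1/|f'|$ is Lipschitz, with a uniform constant, for every integral curve $f$ of a constant multiple of $X$.

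Fix $z$. Along $\varphi_{is}(z)$ we have $|X|\lesssim1/s$ and $\sigma$ is constant. So $M\to0$, and the projected orbit tends to $\bdy\Omega$. Let $f:\HH\to\bdy\Omega$ be a limit of the projected maps $t\mapsto\varphi_{s_nt}(z)$ as $s_n\to\infty$. Their derivatives at $0$ tend to infinity, so the Lipschitz property shows that $f'$ has no zeros. After a lift and a positive rescaling of $t$, we have $f'=X\circ f$.

Let $T$ be large, and let $x$ lie on the inner normal at $f(T+i)$, at distance $\eps$. Along the hyperbolic geodesic from $T+i$ to $i$ we have $\int|f'||dt|\lesssim\log T$. By Gronwall's inequality, $\varphi_{-T}(x)$ is close to $f(i)$ if $\eps=T^{-C_1}$ with $C_1$ large. So $H(x)=H(\varphi_{-T}(x))\lesssim1$.

On the other hand, $Y=X/|f'(T+i)|$ has a smooth extension to a ball of fixed radius about $f(T+i)$, with derivatives bounded independently of $T$. The function $\tau\mapsto r(\exp(\tau Y)f(T+i))$ vanishes near $0\in\C$. So it is bounded by $C_N|\tau|^N$ for every $N$, and
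\[
r(\exp(\tau Y)x)\leq-c\eps+C_N|\tau|^N\qquad\text{for }|\tau|\leq c .
\]
Hence $H(x)\geq c_N\eps^{1/N}/|f'(T+i)|$. Taking $N$ large, we get $1/|f'(T+i)|\lesssim\sqrt T$.

By the Lipschitz property, $1/|f'|\lesssim\iprt t$ on the rectangle $[T,2T]\times[\sqrt T,T]$. So the integral of $|f'|^2\iprt t$ over this rectangle is at least $cT\log T$. For a bounded holomorphic function, Green's formula bounds this integral by $CT$. This contradiction completes the proof.
\end{proof}

\section{Denjoy-Wolff theorem for parabolic flows}\label{Sec:DW}

We call $p\in\bdy\Omega$ {\em simple} if every holomorphic disc in $\clos\Omega$ centered at $p$ is constant. In that case, holomorphic maps from a connected manifold into $\Omega$ that converge to $p$ along a convergent sequence of points converge to $p$ locally uniformly.

\begin{theorem}\label{Thm:Flow}
Let $X$ be a parabolic field. Then $\wt\Omega=\Omega$, so that $X\in\g$, and $X$ has exactly one zero $p\in\bdy\Omega$. Moreover:
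\begin{enumerate}
\item $p$ is simple and $DX(p)=0$;
\item $\omega_p(X(p+\xi))=c\,\omega_p(\xi)^2+O(|\xi|^3)$ for some $c>0$;
\item $\varphi_t\to p$ locally uniformly as $t\to\infty$ in $\clos\HH$.
\end{enumerate}
\end{theorem}

Let $Z\subset\bdy\Omega$ be the projection of the zero set of $X$. Call $p\in Z$ {\em extremal} if $Z$ lies in a closed ball that has $p$ on its boundary. By the maximum principle, every holomorphic disc in $Z$ centered at an extremal point is constant.

We fix an extremal point, translate it to $0$, and work in one sheet of the covering near it. Put $B=DX(0)$. The Taylor series of $\varphi_t$ at $0$ has the form
\[
\Phi_t(\xi)=\sum_{k\geq1}P_k(t,\xi),
\]
where $P_k$ is holomorphic and homogeneous of degree $k$ in $\xi$. Since $B$ is nilpotent, $P_k$ is a polynomial in $t$. In this section $\nu$ denotes a vector with $\omega_0(\nu)=1$.

\begin{lemma}\label{Lem:Simple}
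The point $0$ is simple.
\end{lemma}
\begin{proof}
Let $f$ be a small holomorphic disc in $\clos\Omega$ centered at $0$. The discs $\varphi_t\circ(f+i\eps\nu)$ are uniformly bounded. Letting $\eps\to0$, we see that each coefficient of $\Phi_t\circ f$ is bounded for $t\in\R$. Being a polynomial, it is constant. So $X\circ f=0$, and $f$ is constant by extremality.
\end{proof}

\subsection{The vanishing of the linear part}
We first bound the degree of $P_k$ in $t$. The idea is that a singularity of the flow along a curve $t^aw=\text{const}$, with $a>1$, would have to meet $\HH\times\HH$, where the flow is regular.

\begin{lemma}\label{Lem:Hartogs}
Let $0<\kappa<\kappa'<1$ and let $K$ be a positive integer. For all large $T$ there is a holomorphic map $\Psi$ on $\{|t|<T,\ |w|<T^{-1-\kappa}\}$, with $|\Psi|\leq1$, such that
\begin{itemize}
\item[(i)] the coefficient of $w^k$ in $\Psi$ is $P_k(t,\nu)$ for $1\leq k\leq K$, and $\Psi(t,0)=0$;
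\item[(ii)] $|\Psi(t,w)-\varphi_t(w\nu)|\leq1/T$ at $t=iT/2$, $w=iT^{-1-\kappa'}$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a small $r_0>0$ and a large integer $N$, and put $\eps=T^{-\kappa/3}$. The field
\[
Y(z)=\sum_{j<N}\frac{(-i\eps)^j}{j!}(\partial_\nu^jX)(z+i\eps\nu)
\]
is holomorphic on $B(0,2r_0)\cap(\Omega-i\eps\nu)$. On $B(0,2r_0)\cap\clos\Omega$ we have $Y-X=O(\eps^N)$, together with all derivatives. After subtracting a polynomial of size $O(\eps^N)$, we may assume that $Y$ and $X$ have the same $K$-jet at $0$. The set $U=B(0,r_0)\cap(\Omega-i\eps\nu)$ is pseudoconvex and contains $B(0,c\eps)$.

Let $\rho(S)$ be the supremum of those $\rho$ for which the problem
\[
\partial_t\Psi=Y(\Psi),\qquad\Psi(0,w)=w\nu
\]
has a holomorphic solution $\Psi:\{|t|<S,\ |w|<\rho\}\to U$. Such a solution satisfies (i). We have $\eps\lesssim\rho(1)\lesssim1$. Since $e^{tB}$ grows polynomially, $\rho(T^3)\geq T^{-A}$ for large $T$, with $A$ independent of $N$.

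A holomorphic map from a Reinhardt domain containing the origin into a pseudoconvex open set extends to the complete logarithmically convex hull, with values in the same set. Therefore $\log\rho(S)$ is a concave function of $\log S$.

\smallskip\noindent{\bf Claim~1.} Let $x\in\Omega\cap B(0,r_0)$ with $\delta(x)\geq T^{-A-2}$, and let $t\in\clos\HH$ with $|t|\leq T^3$. Follow the orbits of $X$ and $Y$ from $x$ along $[0,t]$. As long as one of them stays in $B(0,r_0)$, both exist, lie in $\Omega$, and differ by at most $1/T$.

\smallskip\noindent{\itshape Proof of Claim~1.}
By Lemma~\ref{Lem:Depth}, the $X$-orbit has $\delta\geq2T^{-C}$, with $C$ independent of $N$. Let $y(\tau)$ be the $Y$-orbit. As long as $\delta(y(\tau))\geq T^{-C}$, the derivative of $\tau\mapsto\varphi_{t'-\tau}(y(\tau))$ on $[0,t']$ is $O(T^C\eps^N)$, by \eqref{Eq:Cauchy}. So $|y(t')-\varphi_{t'}(x)|\lesssim T^{C+3}\eps^N$. For large $N$, this closes a continuity argument.\hfill$\blacktriangleleft$

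\smallskip
In view of Claim~1, the lemma follows from the next claim.

\smallskip\noindent{\bf Claim~2.} $\rho(T)\geq T^{-1-\kappa}$ for all large $T$.

\smallskip\noindent{\itshape Proof of Claim~2.}
Suppose this fails along a sequence $T\to\infty$. By concavity, the slopes of $\log\rho$ against $\log S$ on $[T,T^2]$ lie in $[-A-1,-1-\kappa/2]$. The slopes are monotone and the logarithmic length of this interval tends to infinity. So, along a subsequence, there are $S=S_T\in[T,T^2]$ and $a>1$ with
\[
\rho(\lambda S)/\rho(S)\to\lambda^{-a}\qquad\text{for every }\lambda>0 .
\]
The maps $\Psi_T(t,w)=\Psi(St,\rho(S)w)$ are then eventually defined on each compact subset of $\mathcal R=\{|t|^a|w|<1\}$. By Cauchy estimates $Y\circ\Psi_T\to0$, so each limit map has values in $Z$. It vanishes for $w=0$. By extremality, $\Psi_T\to0$ on $\mathcal R$.

By Claim~1, the bounded maps $\varphi_{St}(\rho(S)w\nu)$ tend to $0$ on $\mathcal R\cap\HH^2$. By Vitali's theorem they tend to $0$ on $\HH^2$. Using Claim~1 again, we see that $\Psi_T$ continues to each compact subset of $\HH^2$ for large $T$, with values in $U$.

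Put $t=e^\zeta$ and $w=e^{\tau-a\zeta}$, so that $\mathcal R$ corresponds to $\rprt\tau<0$. Let $\theta\in\R$. Since $a>1$, there is $\zeta_\theta$ such that $(\zeta,\tau)=(\zeta_\theta,i\theta)$ corresponds to a point of $\HH^2$. Take $b>0$ small and $\tau_0=i\theta-b$. For each $R$ and all large $T$, the map $\Psi_T$ is defined on
\[
\big(B(\zeta_\theta,R)\times B(\tau_0,\tfrac34b)\big)\cup\big(B(\zeta_\theta,b)\times B(\tau_0,3b)\big).
\]
Hence it extends to $B(\zeta_\theta,\sqrt{bR})\times B(\tau_0,\tfrac32b)$, with values in $U$. Since $R$ and $\theta$ are arbitrary, $\Psi_T$ extends to a neighborhood of the torus $|t|=|w|=1$ that is independent of $T$. (The local extensions agree, because they agree in $\mathcal R$.) Therefore $\Psi_T$ extends to a bidisc with both radii larger than $1$, with values in $U$. This contradicts the definition of $\rho(S)$.\hfill$\blacktriangleleft$

\smallskip
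This completes the proof of the lemma.
\end{proof}

\begin{lemma}\label{Lem:Formal}
The Taylor series of $X$ vanishes on the formal integral curve of $\partial_\nu X$ through $0$.
\end{lemma}
\begin{proof}
Lemma~\ref{Lem:Hartogs} gives $|P_k(t,\nu)|\leq T^{k(1+\kappa)}$ for $|t|<T$. Since $\kappa$ and $\nu$ are arbitrary, $P_k$ has degree at most $k$ in $t$. Let $f_k(\nu)$ be the coefficient of $t^k$.

We show that $f_k(\nu)$ does not depend on $\nu$. Otherwise, let $k$ be least with $f_k(\nu)\neq f_k(\nu')$. Take $\kappa'=1/(4k)$, $\kappa<\kappa'/(k+1)$, and $t,w$ as in Lemma~\ref{Lem:Hartogs}(ii). Then
\[
\varphi_t(w\nu)=\sum_{j\leq k}f_j(\nu)(tw)^j+O\big(T^{-1}+T^{-(\kappa'-\kappa)(k+1)}\big),
\]
and similarly for $\nu'$. So $|\varphi_t(w\nu)-\varphi_t(w\nu')|\asymp T^{-1/4}$. But $\omega_0(\nu-\nu')=0$, so \eqref{Eq:Cauchy} bounds this difference by $C|w|^{1/2}\lesssim T^{-1/2}$. This is a contradiction.

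Put $F(v)=\sum f_kv^k$. Grouping terms, we have the formal expansion
\[
\Phi_t(\xi)=F(t\omega_0(\xi))+t^{-1}F_1(t\xi)+t^{-2}F_2(t\xi)+\cdots,\qquad F_1(\xi)=\xi+O(|\xi|^2).
\]
Substitute this in $\partial_t\Phi=X(\Phi)$ and compare the first two orders. We get
\[
X\circ F=0,\qquad DX\big(F(\omega_0(\xi))\big)F_1(\xi)=\omega_0(\xi)F'(\omega_0(\xi)).
\]
Thus $DX(F(v))$ sends $F_1(v\nu)/v$ to $F'(v)$. Differentiating in a direction $e\in\ker\omega_0$, we see that it annihilates $DF_1(v\nu)e$. These vectors span $\C[[v]]^d$, since at $v=0$ they are $\nu$ and $e$. Hence $(\partial_\nu X)(F(v))=u(v)F'(v)$, where $u\in\C[[v]]$ and $u(0)=1$. So the formal integral curve of $\partial_\nu X$ is a reparametrization of $F$.
\end{proof}

We now turn the formal curve into an analytic disc by unique continuation.

\begin{proposition}\label{Prop:Linear}
We have $B=0$.
\end{proposition}
\begin{proof}
Extend $X$ smoothly to a neighborhood of $0$, and put $W=\partial_\nu X$ and $m=\omega(X)$. We first show that, near $0$,
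\begin{equation}\label{Eq:Gl}
|\omega(W)|\lesssim|X|^{1/2}+|r| .
\end{equation}
On $\bdy\Omega$ we have $m\geq0$. Glaeser's inequality along the real tangent field $\nu/\omega(\nu)$ gives $|\omega(W)|\lesssim\sqrt m+|X|$ there. A general point has the form $z=y-is\nu$, with $y\in\bdy\Omega$, $s\in\R$ and $|s|\asymp|r(z)|$. The derivative of $m$ at $y$ in the direction $i\nu$ is $i\omega(W)+O(|X|)$. So
\[
m(y)\lesssim|X(z)|+|s|\sqrt{m(y)}+s^2 .
\]
Thus $\sqrt{m(y)}\lesssim|X(z)|^{1/2}+|s|$, and \eqref{Eq:Gl} follows.

For small $v\in\C$, let $\Gamma(v)$ be the image of $0$ under the time-one map of $vW$. Put
\[
E=X\circ\Gamma,\qquad\mu(s)=\max_{|v|\leq s}|E(v)|.
\]
By \eqref{Eq:Gl} and Gronwall's inequality along rays, $|r(\Gamma(v))|^2\lesssim\mu(|v|)$. Both $\bar\partial X$ and $\bar\partial W$ are $O(r^2)$, since they vanish on $\clos\Omega$. Differentiating the equation for $\Gamma$ with respect to $\bar v$, we obtain
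\begin{equation}\label{Eq:Dbar}
|\partial_{\bar v}\Gamma(v)|+|\partial_{\bar v}E(v)|\lesssim\mu(|v|).
\end{equation}

By Lemma~\ref{Lem:Formal}, $E$ vanishes to infinite order at $0$. So $A_k=\sup_{|v|\leq R}|E(v)/v^k|$ is finite for all $k$, and $\mu(s)\leq A_ks^k$ for $s\leq R$. Subtract from $E/v^k$ the Cauchy transform of its $\bar v$-derivative, and apply the maximum principle. This gives
\[
A_k\leq R^{-k}\mu(R)+CRA_k,
\]
with $C$ independent of $k$. For small $R$ we get $|E(v)|\leq2\mu(R)(|v|/R)^k$ for all $k$. So $E=0$ near $0$.

Hence $r\circ\Gamma=0$ and, by \eqref{Eq:Dbar}, $\Gamma$ is a holomorphic disc in $Z$. By extremality, $B\nu=\Gamma'(0)=0$. Since $\nu$ is arbitrary, $B=0$.
\end{proof}

\subsection{The quadratic part and the convergence of the flow}
The first step below is a rigidity statement in the spirit of Burns and Krantz \cite{BK}. The third follows the usual construction of orbits along a characteristic direction; compare \cite{Hakim}.

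\begin{proof}[Proof of Theorem~\ref{Thm:Flow}]
Use linear coordinates $(z,w)$ with $w=\omega_0$, and let $Q$ be the quadratic part of $X$ at $0$. The ball $\{\iprt w>C_0|(z,w)|^2\}$ lies in $\Omega$ for some $C_0$.

\step{1}{We have $Q^w=cw^2$ with $c>0$.}
Consider $H_\eps(\xi)=\eps H(\eps\xi)$ on $\{\iprt w>0\}$. The function $t\mapsto H(-\nu/t)$ is finite, positive and superharmonic on $\{\iprt t>C_0|\nu|^2\}$. By \eqref{Eq:Poisson}, no sequence $H_{\eps_n}$ with $\eps_n\to0$ tends to infinity locally uniformly. So each such sequence has a subsequence converging in $L^1_{\rm loc}$ to a nonnegative plurisuperharmonic function $H_0$. By Liouville's theorem, $H_0$ depends only on $w$.

Lemma~\ref{Lem:Height} gives $XH=1/(2i)$ as distributions. Since $B=0$, the limit satisfies $Q^w\,\partial_wH_0=1/(2i)$. Hence $Q^w=cw^2$ with $c\neq0$, and $H_0=\iprt(-1/(cw))+c'$. Since $H_0\geq0$, we have $c>0$ and $c'\geq0$. Rescaling $X$, we assume $c=1$.

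\step{2}{We have $Q(z,0)=0$.}
By Hartogs' lemma, $\liminf H_\eps\geq\iprt(-1/w)$ locally uniformly. Applying \eqref{Eq:Poisson} on each transversal line through $0$, we get
\[
H(z,w)\geq\frac{\iprt w-C_0|(z,w)|^2}{|w|^2}
\]
on the ball above. For small fixed $\zeta$, the point $x=(\sqrt\eps\,\zeta,i\eps)$ thus has $H(x)\geq1/(2\eps)$. Since $0$ is simple, the discs $t\mapsto\varphi_{t/(2\eps)}(x)$, $t\in\D$, converge to a constant. So $X(x)=o(\eps)$. But $X(x)=\eps Q(\zeta,0)+O(\eps^{3/2})$, and hence $Q(\zeta,0)=0$.

\step{3}{An orbit that converges to $0$.}
We now have $Q^z=w(Az+wa)$ for a matrix $A$ and a vector $a$. Choose $\kappa\in(5/6,1)$ different from the real parts of the eigenvalues of $A$. Write $w=-1/t+u$. In the region $|z|\lesssim|t|^{-\kappa}$, $|u|\lesssim|t|^{-3/2}$, the equations of the flow become
\[
\frac{dz}{dt}+\frac{Az}t=o(|t|^{-1-\kappa}),\qquad\frac{du}{dt}+\frac{2u}t=o(|t|^{-5/2}).
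\]
Consider them on the ray $t=is$, $s\geq s_0$, where this region lies in $\Omega$. The two linear operators have right inverses between the corresponding weighted sup-norm spaces, with norms independent of $s_0$. (Integrate from $\infty$ on the generalized eigenspaces of $A$ with real part less than $\kappa$, and from $s_0$ otherwise.) For large $s_0$, the Schauder-Tychonoff theorem gives a solution with $|z|\leq s^{-\kappa}$ and $|u|\leq s^{-3/2}$.

By Gronwall's inequality, the same bounds hold, up to a constant, along the arcs $|t|=s$, $\iprt t\geq s_0$, for large $s$. So there is $x_0$ with $\varphi_t(x_0)\to0$ as $t\to\infty$ in $\clos\HH$.

\step{4}{Conclusion.}
Since $0$ is simple and $\wt\Omega$ is connected, $\varphi_t$ converges locally uniformly on $\wt\Omega$ to our chosen lift of $0$. This holds for every lift of every extremal point. So the covering is trivial and there is only one extremal point. The endpoints of a diameter of $Z$ are extremal, so $Z$ is a single point.
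\end{proof}

\section{Sliding automorphisms along the boundary}\label{Sec:Slide}

Let $G_1$ be the product of $G_0$ and the stabilizer of $z_0$. It is an open subgroup of $G$ in which $G_0$ has finite index.

\begin{proposition}\label{Prop:Slide}
Let $V\in\g$ be parabolic, with $p$ and $c$ as in Theorem~\ref{Thm:Flow}. Then there is a limit field $Y$ with the following property. For every $\lambda>0$ there are $V_+$ and $V_-$ in the closure of $\{\gamma^*V:\gamma\in G_1\}$ such that
\[
V_++V_-=2V+2c\lambda^2Y .
\]
\end{proposition}
\begin{proof}
Let $g_n=\exp(nV)$. Then $g_n\to p$ and $g_n^*V=V$. Fix $\nu$ with $\omega_p(\nu)=1$. By Theorem~\ref{Thm:Limit}, we may assume that $Y_n=\delta_n(Dg_n)^{-1}\nu$ converges to a limit field $Y$. Each compact subset of $\Omega$ is carried by some $g_n$ into a contractible set $\Omega\cap B(p,\eps)$, so $\Omega$ is contractible. All estimates below are locally uniform on $\Omega$, and we pass to subsequences when needed.

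\step{1}{Translation by a distance $\lambda\sqrt{\delta_n}$.}
The functions $U_n=r\circ g_n/\delta_n$ are locally bounded. By \eqref{Eq:Levi}, on affine discs in a compact set we have $\Delta U_n\geq-C(|\nabla U_n|+1)$, and so $\Delta e^{U_n}\geq C^{-1}|\nabla U_n|^2-C$. Integrating both inequalities against a cutoff function, we get on smaller discs
\begin{equation}\label{Eq:Cacc}
\int\big(|\nabla U_n|^2+|\Delta U_n|\big)\lesssim1 .
\end{equation}

Extend the function $\theta$ of Lemma~\ref{Lem:Theta} smoothly to $\C^d$, with $\theta(p)=0$. Since $Dg_n\to0$, that lemma and \eqref{Eq:Cacc} show that $\delta_n^{-1/2}\Delta(\theta\circ g_n)\to0$ in $L^2$, uniformly over these discs.

As $\Omega$ is Stein and contractible, $i\partial\bar\partial$ maps the Fr\'echet space of real functions $v$ with $v,\partial\bar\partial v\in L^2_{\rm loc}$ onto the closed real $(1,1)$-forms in $L^2_{\rm loc}$. By the open mapping theorem, there are $v_n\to0$ in $L^2_{\rm loc}$ and holomorphic functions $F_n$ with
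\[
\iprt F_n=\sqrt{\delta_n}\,v_n-\theta\circ g_n,\qquad\rprt F_n(z_0)=0 .
\]
Green's formula on the discs through a point, averaged over directions and radii, shows that $v_n\to0$ locally uniformly. Hence $F_n\to0$.

Let $\kappa=\frac12\frac{d^2}{ds^2}r(p+s\nu)|_{s=0}$. For real $\lambda$ in a bounded set, put
\[
f_{n,\lambda}=\lambda\sqrt{\delta_n}\,e^{F_n}+i\kappa\lambda^2\delta_n,\qquad S_{n,\lambda}=g_n+f_{n,\lambda}\nu .
\]
The argument of $\omega_{g_n}(\nu)e^{F_n}$ is $\sqrt{\delta_n}\,v_n$. So Taylor's formula gives
\begin{equation}\label{Eq:Same}
r\circ S_{n,\lambda}=r\circ g_n+o(\delta_n).
\end{equation}
In particular, $S_{n,\lambda}$ maps each compact set into $\Omega$ for large $n$. Next,
\[
Y_nF_n=2i\,Y_n(\iprt F_n)=2i\sqrt{\delta_n}\,Y_nv_n+O(\delta_n).
\]
So the holomorphic functions $Y_nF_n/\sqrt{\delta_n}$ tend to $0$ as distributions, and hence locally uniformly. Thus $Y_nf_{n,\lambda}=o(\delta_n)$, and
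\begin{equation}\label{Eq:Det}
DS_{n,\lambda}Y_n=(1+o(1))\delta_n\nu,\qquad\det DS_{n,\lambda}=(1+o(1))\det Dg_n .
\end{equation}

\step{2}{The translated maps are close to automorphisms.}

\smallskip\noindent{\bf Claim.} Let $(\lambda_n)$ be bounded, $\gamma_n\in G$, and suppose that $\phi_n=\gamma_n^{-1}\circ S_{n,\lambda_n}$ converges to a map $\phi:\Omega\to\Omega$. Then $\phi\in G$.

\smallskip\noindent{\itshape Proof of Claim.}
Put $a_n=\phi_n(z_0)$. Since $p$ is simple, $\gamma_n\to p$. By \eqref{Eq:Same} and Theorem~\ref{Thm:Limit}, $|r\circ\gamma_n|\asymp\delta_n$. So Step~1 applies to $\gamma_n$ and gives maps $S'_{n,\lambda}=\gamma_n+f'_{n,\lambda}\nu$.

Choose bounded $\lambda_n'$ such that $e_n=f_{n,\lambda_n}(z_0)+f'_{n,\lambda_n'}(a_n)$ is purely imaginary. Then $S'_{n,\lambda_n'}(a_n)=g_n(z_0)+e_n\nu$, and \eqref{Eq:Same} gives $e_n=o(\delta_n)$. The maps $g_n^{-1}\circ(S'_{n,\lambda_n'}-e_n\nu)$ send $a_n$ to $z_0$. They subconverge to a self-map $\phi'$ of $\Omega$. By \eqref{Eq:Det}, both $\phi'\circ\phi$ and $\phi\circ\phi'$ have a fixed point with Jacobian one. They are automorphisms by Result~\ref{Res:Cartan}, and hence so is $\phi$.\hfill$\blacktriangleleft$

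\smallskip
By properness, we may choose $\eps>0$ such that the closed Kobayashi ball of radius $2\eps$ about $z_0$ is compact and misses $Gz_0\setminus G_1z_0$. The function $\lambda\mapsto K_\Omega(S_{n,\lambda}(z_0),G_1z_0)$ is continuous and vanishes at $0$. If it equalled $\eps$ at bounded values $\lambda_n$, the Claim would give a point of $Gz_0$ at distance exactly $\eps$ from $G_1z_0$, which is impossible. So, for fixed $\lambda$, it is eventually less than $\eps$. Applying the Claim once more and absorbing the limit into $\gamma_n$, we find $\gamma_n^\pm\in G_1$ with
\begin{equation}\label{Eq:Close}
(\gamma_n^\pm)^{-1}\circ S_\pm\to\mathrm{id},\qquad\text{where }S_\pm=S_{n,\pm\lambda}.
\end{equation}

\step{3}{The second difference.}
Put $m=\omega(V)$. Since $Dg_nV=V\circ g_n$ and $DV(p)=0$, the vector $V\circ S_\pm-DS_\pm V$ is the sum of a multiple of $\nu$ and a vector of length $o(\sqrt{\delta_n})$ in $\ker\omega_{S_\pm}$. By \eqref{Eq:Close} and \eqref{Eq:Cauchy}, the image of the latter under $(DS_\pm)^{-1}$ tends to $0$. We find the multiple of $\nu$ by applying $\omega_{S_\pm}$, and we use $m\circ g_n=-2i\delta_nVU_n$. With \eqref{Eq:Det}, this gives
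\begin{gather*}
S_\pm^*V=V+(1+o(1))\,b_\pm Y_n+o(1),\\
\delta_nb_\pm=m\circ S_\pm-m\circ g_n+2i\,V(r\circ S_\pm-r\circ g_n).
\end{gather*}
The estimate \eqref{Eq:Cacc} holds equally for $r\circ S_\pm/\delta_n$. So the last term, divided by $\delta_n$, is bounded in $L^2_{\rm loc}$. It tends weakly to $0$ by \eqref{Eq:Same}.

By Theorem~\ref{Thm:Flow}, $m(p+\xi)=c\,\omega_p(\xi)^2+O(|\xi|^3)$. Hence
\[
m\circ S_++m\circ S_--2m\circ g_n=2c\lambda^2\delta_n+o(\delta_n).
\]
Since $m\geq0$ on $\bdy\Omega$ and $dm(p)=0$, each $m\circ S_\pm$ is within $o(\delta_n)$ of $[0,\infty)$. So $|m\circ S_\pm|\leq2|m\circ g_n|+O(\delta_n)$. By \eqref{Eq:Cacc}, the $b_\pm$ are therefore bounded in $L^2_{\rm loc}$, and $b_++b_-\to2c\lambda^2$ weakly. Thus the holomorphic fields $S_\pm^*V$ subconverge to fields $V_\pm$ with the required sum. By \eqref{Eq:Close}, $(\gamma_n^\pm)^*V\to V_\pm$.
\end{proof}

\section{Classification of the domains}\label{Sec:Proofs}

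In this section we assume that $G$ is not compact, except where stated.

\subsection{The existence of a contraction}
The boundedness argument in the next proof is the one used by Conze and Guivarc'h \cite{CG} for distal linear groups.

\begin{proposition}\label{Prop:Contraction}
There are a parabolic field $V\in\g$, with zero $p$, and $g\in G_0$ such that $g(p)=p$, $g^n\to p$ on $\Omega$, and all eigenvalues of $Dg(p)$ have modulus less than one.
\end{proposition}
\begin{proof}
Let $\mathcal C=\{V\in\g:\omega(V)\geq0\text{ on }\bdy\Omega\}$. This is the set of inward fields in $\g$, so it is a closed convex $G$-invariant cone. It contains no line, because bounded entire orbits are constant. By Theorems~\ref{Thm:Limit} and~\ref{Thm:Flow}, limit fields exist, and they are nonzero elements of $\mathcal C$. Let $\mathfrak h$ be the span of $\mathcal C$.

Suppose that every element of $G_0$, and hence of $G_1$, has only unimodular eigenvalues on $\mathfrak h$. Take a composition series $0=F_0\subset F_1\subset\cdots$ of the $G_1$-module $\mathfrak h\otimes\C$. On each quotient $F_j/F_{j-1}$, the image of $G_1$ has bounded traces and, by Burnside's theorem, spans the matrix algebra. So this image is bounded.

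Let $j$ be least such that $F_j$ contains a limit field $V$, and apply Proposition~\ref{Prop:Slide}. Then $Y\in F_j$, and the class of $\lambda^2Y$ in $F_j/F_{j-1}$ is bounded as $\lambda\to\infty$. So $Y\in F_{j-1}$, a contradiction.

Thus some $g_1\in G_0$ has spectral radius $\mu>1$ on $\mathfrak h$. By the Perron-Frobenius theorem for cones \cite{Birkhoff}, there is $V\in\mathcal C\setminus\{0\}$ with $g_1^*V=\mu V$. This field has a zero in $\clos\Omega$, since $|V|\lesssim1/s$ along $\exp(isV)z_0$. At a zero $y$, the matrix $DV(g_1^ny)$ is conjugate to $\mu^nDV(y)$. As $DV$ is bounded, $DV(y)$ is nilpotent. By Result~\ref{Res:Cartan}, there is no interior zero. So $V$ is parabolic.

The unique zero $p$ of $V$ is fixed by $g=g_1^{-1}$. Put $\Lambda=Dg(p)$. Then $\omega_p\circ\Lambda$ is a positive multiple of $\omega_p$, and Theorem~\ref{Thm:Flow}(2) shows that the multiplier is $1/\mu<1$. Extend $g$ smoothly across $p$. Its strong stable manifold at $p$ is then transversal to $\bdy\Omega$. So there are $a\in\Omega$ and $q<1$ with $|g^n(a)-p|\lesssim q^n$. Since $p$ is simple, $g^n\to p$ and $Dg^n\to0$ on $\Omega$.

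Suppose that $\Lambda$ has an eigenvalue $\beta$ of maximal modulus with $|\beta|\geq1$. Let $\ell$ be a unit covector with $\ell\Lambda=\beta\ell$. Put $A_n=Dg^n(g^ka)$ and $E_n=Dg(g^{k+n}a)-\Lambda=O(q^{k+n})$. For each $\eps>0$ we have $|A_n|\lesssim(|\beta|+\eps)^n$, uniformly in $k$. Hence
\[
\beta^{-n}\ell A_n=\ell+\sum_{j<n}\beta^{-j-1}\ell E_jA_j=\ell+O(q^k).
\]
For large $k$ this contradicts $A_n\to0$.
\end{proof}

\subsection{The homogeneous model}
The next lemma is essentially the theorem of Kim and Yoccoz \cite{KY} on CR contractions. We include a short proof of the form we need.

\begin{lemma}\label{Lem:Model}
There are weights $\alpha_j\in(0,1)$, a real polynomial $P$ without pluriharmonic terms satisfying $P(t^{\alpha_1}z_1,\dots,t^{\alpha_{d-1}}z_{d-1})=tP(z)$ for $t>0$, and a biholomorphism
\[
\Psi:\Omega\to D=\{(z,w):\iprt w>P(z)\}
\]
that extends to a diffeomorphism of an open subset of $\clos\Omega$ onto $\clos D$, with $\Psi(p)=0$.
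\end{lemma}
\begin{proof}
Take $p=0$ and $\Lambda$ in Jordan form, with eigenvalues $\lambda_j$. Put $\lambda=1/\mu$, and give the $j$-th coordinate the weight $\log|\lambda_j|/\log\lambda$.

The Taylor series of $g$ is holomorphic. By the Poincar\'e-Dulac theorem, it is formally conjugate to a triangular polynomial automorphism $g_0$ that has only resonant terms, and so is weighted homogeneous. By Sternberg's theorem \cite{Sternberg} (see also \cite{KY}), a formal conjugacy between smooth contractions is the Taylor series of a smooth local conjugacy. So there is a smooth $\Psi$ with holomorphic Taylor series and $\Psi\circ g=g_0\circ\Psi$. If $\Psi_N$ is a Taylor polynomial of $\Psi$ of high degree, then $\Psi=\lim g_0^{-n}\circ\Psi_N\circ g^n$. Thus $\Psi$ is holomorphic in $\Omega$.

Put $r_0=r\circ\Psi^{-1}$. Then $r_0\circ g_0=ur_0$ with $u$ smooth and $u(0)=\lambda$. The product
\[
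r_1=r_0\prod_{n\geq0}(u\circ g_0^n/\lambda)
\]
is a smooth defining function with $r_1\circ g_0=\lambda r_1$. On polynomials of weight $s$, composition with $g_0$ has eigenvalues of modulus $\lambda^s$. So the Taylor series of $r_1$ is a polynomial of weight one. The flat remainder satisfies the same functional equation, and therefore vanishes.

The formula $\Psi=g_0^{-n}\circ\Psi\circ g^n$ extends $\Psi$ to a diffeomorphism of the basin of $p$ in $\clos\Omega$ onto $\{r_1\leq0\}$. This basin contains $\Omega$. Write $r_1=P-\iprt w$, where $w$ is holomorphic and $P$ has only mixed terms. Use $w$ in place of one of the coordinates of weight one. The polynomial $P$ involves only coordinates of weight less than one. All the remaining coordinates occur in it, since $D$ contains no complex line.
\end{proof}

\subsection{Proofs of the main results}
The use of a vector field of weight one in the following proof goes back to Bedford and Pinchuk \cite{BP91}.

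\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
$(1)\Rightarrow(2)$. Identify $\Omega$ with the domain $D$ of Lemma~\ref{Lem:Model}. Then $\g$ contains
\[
T=\partial_w,\qquad E=w\partial_w+\sum\alpha_jz_j\partial_{z_j}.
\]
All elements of $\g$ are smooth at $0$. Under the dilations generated by $E$, a generalized eigenvector of $\operatorname{ad}E$ transforms by $t^s$ times a polynomial in $\log t$. So its Taylor series has pure weight $s$, and its flat remainder vanishes. Hence $\g$ consists of polynomial fields and is graded by weight.

By Theorem~\ref{Thm:Flow}(2), a positive multiple of the weight-one component of $V$ has the form
\[
W=\big(w^2+wf_1(z)+f_2(z)\big)\partial_w+\big(wA(z)+B(z)\big)\cdot\partial_z\in\g .
\]
As $0<\alpha_j<1$, we have $A(0)=0$, and $f_1,f_2,B$ vanish to second order at $0$.

The field $R=T+W$ vanishes at $(0,i)\in D$, with linear part $(iDA(0),2i)$. By Result~\ref{Res:Cartan}, $DA(0)$ has real eigenvalues. It commutes with $\operatorname{diag}(\alpha_j)$. So the field $[T,W]-2E$, which vanishes at $(0,i)$, has only real eigenvalues there. By Result~\ref{Res:Cartan} it is zero. Therefore
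\[
[T,W]=2E,\qquad[E,T]=-T,\qquad[E,W]=W .
\]

On the span of these three fields, $\operatorname{ad}R$ has eigenvalues $0,\pm2i$. So $\phi=\exp(\pi R)$ commutes with the translations and the dilations. Hence $\phi$ is a weighted homogeneous polynomial map. It fixes $(0,i)$, with derivative
\[
L=\operatorname{diag}(e^{2\pi i\alpha_1},\dots,e^{2\pi i\alpha_{d-1}},1).
\]
The map $L$ commutes with every weighted homogeneous map. So the iterates $L^{-n}\phi^n$ of $L^{-1}\phi$ are bounded near $(0,i)$, and $\phi=L$ by Result~\ref{Res:Cartan}.

Thus $P$ is invariant under $L$. Each monomial $z^I\bar z^J$ of $P$ therefore has $\alpha\cdot I-\alpha\cdot J\in\Z$. These two numbers are positive and their sum is $1$, so both equal $\frac12$. It follows that $P(e^{\alpha\tau}z)=e^{\rprt\tau}P(z)$ for $\tau\in\C$, where $e^{\alpha\tau}z=(e^{\alpha_j\tau}z_j)_j$. If $P(z)\leq0$ for some $z\neq0$, then $\tau\mapsto(e^{\alpha\tau}z,i)$ is a nonconstant entire curve in $D$, which is impossible. So $P>0$ off the origin. Restricting $P$ to the axes gives $\alpha_j=1/(2m_j)$ with integers $m_j$. Since $D$ is pseudoconvex, $P$ is plurisubharmonic.

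The Cayley map
\[
(z,w)\mapsto\Big(\big(z_j(1+w)^{-1/m_j}\big)_j,\ i\,\frac{1-w}{1+w}\Big)
\]
is a diffeomorphism of $\clos{E_P}\setminus\{(0,-1)\}$ onto $\clos D$. Composing it with $\Psi^{-1}$, we get a biholomorphism $E_P\to\Omega$ that extends as a local diffeomorphism of the closures off $(0,-1)$. The rotation $w\mapsto-w$ corresponds to an element of $G_0$, which is a diffeomorphism of $\clos\Omega$ by Corollary~\ref{Cor:Smooth}. So our map extends as a local diffeomorphism at $(0,-1)$ too. A local diffeomorphism of the compact closures that is bijective on the interiors is a diffeomorphism.

$(2)\Rightarrow(1)$. The Cayley map identifies $E_P$ with $\{\iprt w>P(z)\}$, which admits the real translations in $w$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:GK}]
The boundary of $E_P$ is compact and real-analytic. So it contains no complex curve \cite{DF78}, and it is of finite type \cite{DA}. At each boundary point, the Taylor series of the map in Theorem~\ref{Thm:Main} is a formal biholomorphism. Hence the map preserves finite type.
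\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:DW}]
Smoothly bounded pseudoconvex domains of finite type are visibility domains and have the Denjoy-Wolff property \cite{BZ}. So the first assertion follows from Corollary~\ref{Cor:GK}. If $G$ is compact, then every automorphism has relatively compact orbits. This gives the second assertion.
\end{proof}

\section{Examples}

\begin{example}
By Corollary~\ref{Cor:GK}, one boundary point of infinite type makes $\Aut(\Omega)$ compact. This applies to every smoothly bounded pseudoconvex domain with an analytic disc in its boundary. It also applies to the smooth convex domains of Bracci and \"Okten \cite{BO}. On these, every automorphism satisfies the Denjoy-Wolff dichotomy, although some holomorphic self-map does not. So the criterion of Benini and Bracci in terms of automorphisms has no direct analogue for smooth convex domains in higher dimensions.
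\end{example}

\begin{example}
Corollary~\ref{Cor:DW} needs boundary regularity. Let $\phi$ be a parabolic automorphism of $\D$. The automorphism $(z,w)\mapsto(\phi(z),-w)$ of the bidisc has divergent iterates and no Denjoy-Wolff point.
\end{example}

\end{document}
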